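# Topological entanglement entropy is stable under weak perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the von Neumann topological entanglement entropy of the toric code, of quantum double models and of string-net models equals $\log\mathcal D$ after any sufficiently weak local perturbation of the Hamiltonian. This holds for both the Kitaev–Preskill and the Levin–Wen partition. At length scale $\ell$ the error is $O(\ell^{-\kappa})$ for every $\kappa<1/2$, uniformly in the system size. The entanglement bootstrap axioms hold with the same error. No uniform error bound can decay faster than every power of $\ell$.

## 1. Introduction

### 1.1 The problem and previous results

Kitaev and Preskill [1] and Levin and Wen [2] proposed that, in a gapped two-dimensional ground state, a certain combination $\gamma$ of entropies of large regions equals $\log\mathcal D$. Here $\mathcal D$ is the total quantum dimension of the anyons.

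The formula holds for the standard solvable models. It does not hold throughout a phase: as Bravyi first observed, a constant-depth circuit can add a "spurious" contribution that persists at all scales [3, 4].

This leaves a basic question. Does the formula survive an arbitrary *weak* perturbation of a solvable model, with the strength fixed as the regions grow? The simplest instance is the toric code in a small magnetic field. Stability of the gap [5] does not answer the question, since the spurious examples are also gapped.

The best previous results that I know are the following.

- Kim [6] showed that the change in $\gamma$ is superpolynomially small in the size of the regions, to **first order** in the perturbation.
- Kim, Levin, Lin, Ranard and Shi [7] proved the **inequality** $\gamma\ge\log\mathcal D$ for the Levin–Wen partition and constant-depth circuits. Levin [8] gave another proof. Reference [7] leaves open the Kitaev–Preskill partition, and asks when equality holds.
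- Perturbative and averaged stability results exist for **Rényi-2** quantities [9].
- For **Pauli stabilizer** models, Han et al. [10] remove the spurious term by changing the partition.

A related question is whether the entanglement bootstrap axioms [11] hold approximately away from solvable points. See [12] for this expectation and its connection with Haag duality.

We answer both questions for all sufficiently weak perturbations, with no assumption of symmetry, translation invariance or genericity.

### 1.2 Setting

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$ with the $\ell^\infty$ distance and a $d$-dimensional space at each site. Write $\mathcal A(Z)$ for the operators supported in $Z$. Let $S$ be the von Neumann entropy, and put
$$S(A|B)=S(AB)-S(B),\qquad I(A:C|B)=S(A|B)-S(A|BC).$$
By strong subadditivity, $I(A:C|B)$ is nonnegative. It does not increase when part of $A$ or $C$ is discarded or moved into $B$. We call this *monotonicity*.

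**Reference states.** For a point $c$ with half-integer coordinates, let $Q(c,r)$ be the $2r\times2r$ square of sites centred at $c$. A *sector* at $c$ is a union of zero to four cyclically consecutive quadrants.

Let $X$ be a sector, and let $B$ and $D$ be the parts of the annulus $Q(c,r')\setminus Q(c,r)$ inside and outside $X$. For a unit vector $\psi$ put
$$\Delta_\psi(c,X;r,r')=I\big(Q(c,r):\Lambda\setminus Q(c,r')\,\big|\,B\big)=S(Q(c,r)|B)+S(Q(c,r)|D).$$
The second equality uses purity. It shows that $\Delta_\psi$ depends only on the marginal on $Q(c,r')$.

A unit vector $\Omega$ is a *reference state of range $r_0$* if
$$\Delta_\Omega(c,X;r,r+r_0)=0\qquad\text{for all }c,\ X,\ \text{and }r_0\le r\le L/4-r_0. \tag{1}$$
These are the bootstrap axioms A0 (for $X$ empty or full) and A1 (otherwise), restricted to square annuli. After grouping finitely many spins into each site, the ground states of the toric code, quantum double and string-net models are reference states [2, 11].

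**Partitions.** Let each letter below denote an $\ell\times\ell$ cell. All other sites belong to $D$.
$$\text{Kitaev–Preskill: }\begin{matrix}A&B\\ C&C\end{matrix}\qquad\qquad\text{Levin–Wen: }\begin{matrix}A&B&C\\A&D&C\\A&B&C\end{matrix}$$
On the respective partitions define
$$\gamma^{\rm KP}_\ell=S(AB)+S(BC)+S(AC)-S(A)-S(B)-S(C)-S(ABC),$$
$$\gamma^{\rm LW}_\ell=\tfrac12I(A:C|B).$$
For the solvable models above, both equal $\log\mathcal D$ once $\ell$ exceeds a constant [1, 2, 11].

**Weak evolutions.** A function is *rapidly decreasing* if it is positive, nonincreasing and $O(r^{-p})$ for every $p$. Fix such a function $F$.

A unitary $U$ is an *$\varepsilon$-weak evolution* if it is generated over $s\in[0,1]$ by
$$H(s)=\sum_{u\in\Lambda}\sum_{r\ge0}h_{u,r}(s),\qquad\|h_{u,r}(s)\|\le\varepsilon F(r).$$
Each *term* $h_{u,r}$ is self-adjoint, piecewise continuous in $s$, and supported in the ball $b(u,r)$. A term *meets* a set if its ball does. Deleting terms preserves weakness.

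### 1.3 Results

**Theorem 1.** There is $\varepsilon_0=\varepsilon_0(F,r_0)>0$, and for each $\kappa\in(0,\frac12)$ a constant $K=K(F,r_0,d,\kappa)$, such that the following holds. Let $\Omega$ be a reference state of range $r_0$, let $U$ be an $\varepsilon_0$-weak evolution, and put $\psi=U\Omega$. For all $1\le\ell\le L/12$:

(a) $\Delta_\psi(c,X;\ell,2\ell)\le K\ell^{-\kappa}$ for every $c$ and every sector $X$ at $c$.

(b) $|\gamma_\ell(\psi)-\gamma_\ell(\Omega)|\le K\ell^{-\kappa}$ for both $\gamma^{\rm KP}$ and $\gamma^{\rm LW}$.

**Corollary 2.** Let $H_0$ be the toric code, a quantum double model or a Levin–Wen string-net model, and let $\mu>0$. There is $\eta_0>0$ such that the following holds for all large $L$. Let $H_1=\sum_{u,r}v_{u,r}$, where $v_{u,r}$ is self-adjoint, supported in $b(u,r)$, and satisfies $\|v_{u,r}\|\le\eta_0e^{-\mu r}$. Then, for each $\kappa<\frac12$, every ground state $\psi$ of $H_0+H_1$ satisfies (a) and
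$$|\gamma^{\rm KP}_\ell(\psi)-\log\mathcal D|+|\gamma^{\rm LW}_\ell(\psi)-\log\mathcal D|\le K\ell^{-\kappa}\qquad(1\le\ell\le L/12).$$
The constant $K$ depends only on the model, $\mu$ and $\kappa$.

The spurious examples show that smallness cannot be dropped from Theorem 1. Section 6 shows that its error bound cannot be made superpolynomial. I do not claim that the exponent $1/2$ is optimal.

### 1.4 Method

The proof resembles in outline that of Netočný and Redig's large deviation theorem for quantum spin systems [13]. They had to remove a boundary term that the usual operator inequalities do not control. They absorbed the large but factorized part of their problem into the reference state, and expanded only the weak coupling, in connected ordered sequences (polymers). Their bounds on the polymer weights use only that a state has norm one. The convergence threshold is therefore independent of what was absorbed, and of the local dimension.

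Our obstacle is similar. The perturbation acts along boundaries of length $\ell$, so $U$ is far from the identity. We divide an annulus into layers. At each layer, everything that factorizes is absorbed into the reference state, which remains an exact Markov chain. What remains is a unitary within $O(\varepsilon)$ of the identity (Section 3).

We expand in these remainders (Section 2). The recovery maps of the reference states have norm one, like the product state of [13]. The polymers are intervals of layers. A Hilbert space argument then converts the expansion into an entropy bound.

## 2. Imperfect recovery improves with distance

This section uses no geometry. Let $\psi$ be a unit vector on finitely many $d$-dimensional sites, partitioned into layers $Y_0,\dots,Y_{n+1}$. We call $Y_0$ the core and write $E=Y_{n+1}$. For $1\le j\le n$, the layer $Y_j$ is split into $B_j$ and $D_j$. The symbols $Y_{<j}$, $Y_{>j}$ and $Y_{\ge j}$ denote unions of layers.

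For $1\le j\le n+1$, let $P_j$ be the projection onto $\mathcal A(Y_{<j})\psi$. Then $P_1\le\dots\le P_{n+1}$. By the Schmidt decomposition, $P_j$ is the support projection of the marginal on $Y_{\ge j}$. In particular $P_j\in\mathcal A(Y_{\ge j})$.

Call layer $j$ *$q$-recoverable* if there is a unital completely positive map $\mathcal E_j:\mathcal A(B_jY_{>j})\to\mathcal A(B_j)$ with the following property. Extend $\mathcal E_j$ by the identity on $Y_{<j}$, and set
$$\mathcal K_jT=P_j(T-\mathcal E_jT)P_j .$$
Then $\|\mathcal K_jT\|\le q\|T\|$ for all $T\in\mathcal A(Y_{<j}B_jY_{>j})$.

**Lemma 3.** Suppose that $\psi=V\phi$, where $V\in\mathcal A(Y_j)$ is unitary and $I(Y_{<j}:Y_{>j}|B_j)_\phi=0$. Then layer $j$ is $4\|V-1\|$-recoverable.

*Proof.* Vanishing conditional mutual information gives a channel from $B_j$ to $B_jY_{>j}$ that recovers the marginal of $\phi$ on $Y_{<j}B_jY_{>j}$ from its marginal on $Y_{<j}B_j$ [14]. Let $\mathcal E_j$ be its adjoint, and put $T'=T-\mathcal E_jT$.

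For $a,b\in\mathcal A(Y_{<j})$ we have $\mathcal E_j(a^*Tb)=a^*(\mathcal E_jT)b$. Hence $\langle a\phi,T'b\phi\rangle=0$. Since $V$ commutes with $a$ and $b$, this says $P_jVT'V^*P_j=0$. Therefore
$$\mathcal K_jT=P_j(T'-VT'V^*)P_j .$$
The claim follows from $\|T'\|\le2\|T\|$. ∎

Thus $\mathcal K_j$ plays the role of a Mayer factor. Its bound does not depend on the reference state $\phi$ or on the size of the layer.

**Theorem 4.** Suppose that layers $1,\dots,n$ are $q$-recoverable, with $q<1$. Let $x\in Y_0$ be a site, let $B_0\subset Y_0\setminus\{x\}$, and put $B=B_0B_1\cdots B_n$. Then
$$I(x:E|B)_\psi\le\frac{d\,(2+6\log n)}{(1-q)\sqrt n}.$$

*Proof.* **Step 1: a projection formula.** This step uses the variational representation of relative entropy due to Pusz–Woronowicz and Kosaki [15]. We derive what we need.

Let $\rho=|\psi\rangle\langle\psi|$ and $\sigma=d^{-1}1_x\otimes\operatorname{tr}_x\rho$. The state $\sigma$ is the average of the conjugates of $\rho$ by the $d^2$ Weyl unitaries at $x$. Hence $\rho\le d^2\sigma$, and the ranges of $\rho$ and $\sigma$ lie in that of $P_1$. Also
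$$I(x:E|B)=D(\rho_{xBE}\|\sigma_{xBE})-D(\rho_{xB}\|\sigma_{xB}).$$

Fix $t>0$. In the Hilbert space of pairs of operators, with the Hilbert–Schmidt inner product, define
$$JT=(T\rho^{1/2},\sqrt t\,\sigma^{1/2}T),\qquad e=(\rho^{1/2},0).$$
Then $\|JT\|\le\sqrt{1+t}\,\|T\|$.

For $Z=xB$ or $Z=xBE$, take spectral decompositions $\rho_Z=\sum_\lambda\lambda p_\lambda$ and $\sigma_Z=\sum_\nu\nu p'_\nu$. Put
$$z_Z=\sum_{\lambda,\nu>0}\frac{\lambda}{\lambda+t\nu}\,p'_\nu p_\lambda\in\mathcal A(Z).$$
The support of $\rho_Z$ lies in that of $\sigma_Z$, so $z_Z\rho_Z+t\sigma_Zz_Z=\rho_Z$. Equivalently, $\langle JT,Jz_Z\rangle=\langle JT,e\rangle$ for all $T\in\mathcal A(Z)$. Thus $Jz_Z$ is the orthogonal projection of $e$ onto $J\mathcal A(Z)$, and
$$f_Z(t):=\|Jz_Z\|^2=\operatorname{tr}(\rho_Zz_Z)=\sum_{\lambda,\nu>0}\frac{\lambda\operatorname{tr}(p'_\nu p_\lambda)}{1+t\nu/\lambda}.$$
The identity $\int_0^\infty\big(\frac1{1+ty}-\frac1{1+t}\big)\frac{dt}t=-\log y$ gives
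$$D(\rho_Z\|\sigma_Z)=\int_0^\infty\Big(f_Z(t)-\frac1{1+t}\Big)\frac{dt}t .$$

Set $z=z_{xBE}-z_{xB}$ and $\xi=Jz$. The two subspaces are nested, so
$$\xi\perp J\mathcal A(xB),\qquad\delta(t):=f_{xBE}(t)-f_{xB}(t)=\|\xi\|^2=\langle\xi,e\rangle,$$
and
$$I(x:E|B)=\int_0^\infty\delta(t)\,\frac{dt}t. \tag{2}$$

We also need an operator norm bound. The Fourier transform of $1/\cosh\pi s$ gives
$$z_Z=\frac1{\sqrt t}\int_{\mathbb R}\frac{t^{is}}{2\cosh\pi s}\;\sigma_Z^{is}\,\big(\sigma_Z^{-1/2}\rho_Z^{1/2}\big)\,\rho_Z^{-is}\,ds,$$
where powers are taken on supports. The bracket has norm at most $d$, because $\rho_Z\le d^2\sigma_Z$. Hence
$$\|z_Z\|\le\frac d{2\sqrt t},\qquad\|z\|\le\frac d{\sqrt t}. \tag{3}$$

**Step 2: the polymer expansion.** Define increasing orthogonal projections on pairs by $\Pi_j(\alpha,\beta)=(P_j\alpha,\beta P_j)$. Recall that $P_j\rho=\rho$, that $P_j\sigma=\sigma$, and that $P_j$ commutes with $\mathcal A(Y_{<j})$. Therefore
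$$\Pi_jJT=JT\quad\text{for }T\in\mathcal A(Y_{<j}),\qquad\Pi_jJT=\Pi_jJ(P_jTP_j)\quad\text{for all }T. \tag{4}$$
Put $\xi_0=\Pi_1\xi$ and $\xi_j=(\Pi_{j+1}-\Pi_j)\xi$ for $1\le j\le n$.

For $0\le j\le n$, let $M_j=\mathcal A(xB_0\cdots B_jY_{>j})$. Then $z\in M_n\subset\dots\subset M_0$.

Let $j\ge1$ and $T\in M_j$. The operator $\mathcal E_jT$ belongs to $\mathcal A(xB_0\cdots B_j)$, and hence to both $\mathcal A(xB)$ and $\mathcal A(Y_{<j+1})$. By (4) and orthogonality,
$$\langle\Pi_{j+1}\xi,J\mathcal E_jT\rangle=\langle\xi,J\mathcal E_jT\rangle=0 .$$
We may therefore replace $T$ by $T-\mathcal E_jT$ in $\langle\Pi_{j+1}\xi,JT\rangle$. Writing $\Pi_{j+1}\xi=\xi_j+\Pi_j\xi$ and using (4) again, we get
$$\langle\Pi_{j+1}\xi,JT\rangle=\langle\xi_j,J(T-\mathcal E_jT)\rangle+\langle\Pi_j\xi,J\mathcal K_jT\rangle .$$

Since $P_j\in M_{j-1}$, we have $\mathcal K_jT\in M_{j-1}$, so this identity can be iterated. Give the interval $[i,j]$ the ordered weight
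$$\mathcal W_{i,j}=\mathcal K_i\mathcal K_{i+1}\cdots\mathcal K_j:M_j\to M_{i-1},\qquad\|\mathcal W_{i,j}\|\le q^{\,j-i+1},$$
and let $\mathcal W_{j+1,j}=\mathrm{id}$. For $0\le j\le n$ and $T\in M_j$ we obtain
$$\langle\Pi_{j+1}\xi,JT\rangle=\sum_{i=1}^j\big\langle\xi_i,J(\mathrm{id}-\mathcal E_i)\mathcal W_{i+1,j}T\big\rangle+\langle\xi_0,J\mathcal W_{1,j}T\rangle. \tag{5}$$

**Step 3: a growth estimate.** This is an argument of Saint-Venant type. Let $a_i=\|\xi_i\|$ and
$$u_j=\|\Pi_{j+1}\xi\|^2=a_0^2+\dots+a_j^2 .$$
Take $T=z$ in (5). The left side becomes $u_j$. With $k=d\sqrt{(1+t)/t}$, the bound (3) and Cauchy–Schwarz give
$$u_j\le2k\sum_{i=0}^jq^{j-i}a_i,\qquad u_j^2\le\frac{4k^2}{1-q}\sum_{i=0}^jq^{j-i}a_i^2 .$$
Suppose $a_0>0$. Divide by $u_j^2$, use $u_j\ge u_i$, and sum over $0\le j\le n$:
$$n+1\le\frac{4k^2}{(1-q)^2}\sum_{i=0}^n\frac{a_i^2}{u_i^2}\le\frac{8k^2}{(1-q)^2a_0^2}.$$
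The last step uses $a_i^2/u_i^2\le u_{i-1}^{-1}-u_i^{-1}$ for $i\ge1$. So in all cases
$$a_0\le\frac{3k}{(1-q)\sqrt n}.$$

**Step 4: integration.** The vector $e_0=e-(1+t)^{-1}J1$ lies in the range of $\Pi_1$ and has norm $\sqrt{t/(1+t)}$. Since $\xi\perp J1$,
$$\delta(t)=\langle\xi,e_0\rangle\le a_0\|e_0\|\le\frac{3d}{(1-q)\sqrt n}.$$
The identity $\|\xi\|^2=\langle\xi,e_0\rangle$ also gives $\delta(t)\le\|e_0\|^2\le t$. Finally, (3) gives $\delta(t)\le f_{xBE}(t)\le d/(2\sqrt t)$.

Use these three bounds in (2) on $[1/n,n]$, $(0,1/n)$ and $(n,\infty)$ respectively. The result is
$$I(x:E|B)\le\frac{6d\log n}{(1-q)\sqrt n}+\frac1n+\frac d{\sqrt n}.\qquad∎$$

We next replace the site $x$ by the whole core, at a cost that does not depend on the size of the core.

**Corollary 5.** Let $n\ge2$. Suppose that for each $1\le j\le n$ we have $\psi=V_j\phi_j$, where $V_j\in\mathcal A(Y_j)$ is unitary,
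$$\|V_j-1\|\le\tfrac18,\qquad I(Y_{<j}:Y_{>j}|B_j)_{\phi_j}=0 .$$
Suppose also that $V_1$ acts on at most $m$ sites. Then, with $B=B_1\cdots B_n$,
$$I(Y_0:E|B)_\psi\le\frac{4md\,(2+6\log n)}{\sqrt{n-1}}.$$

*Proof.* Let $Z$ be the part of the support of $V_1$ in $D_1$. Since $V_1$ acts within $BZ$, the quantity $I(Y_0:E|BZ)$ is the same in $\psi$ and $\phi_1$. Monotonicity and the chain rule give
$$\begin{aligned}I(Y_0:E|B)_\psi&\le I(Z:E|B)_\psi+I(Y_0:E|BZ)_{\phi_1}\\&\le I(Z:E|B)_\psi+I(Z:E|Y_0B)_{\phi_1}+I(Y_0:E|B)_{\phi_1}.\end{aligned}$$
The last term is at most $I(Y_0:Y_{>1}|B_1)_{\phi_1}=0$.

Now regard $Y_0Y_1$ as the core. By Lemma 3, layers $2,\dots,n$ are $\frac12$-recoverable for $\psi$. The same holds for $\phi_1=V_j(V_1^*\phi_j)$, because $V_1$ acts within $Y_{<j}$ for $j\ge2$. By the chain rule, each of the two remaining terms is a sum of at most $m$ single-site terms of the form in Theorem 4. ∎

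## 3. Absorbing the factorized part of the evolution

From now on $\varepsilon\le1$. Fix $\kappa\in(0,\frac12)$ and set
$$\alpha=\tfrac14\big(\tfrac12-\kappa\big),\qquad w=\lceil\ell^\alpha\rceil .$$
We may assume that $\ell$ is large. For bounded $\ell$, Theorem 1 follows by increasing $K$.

A quantity is *negligible* if it is $O(\ell^{-p})$ for every $p$, with constants depending only on $p,F,r_0,d,\kappa$. We write $\approx$ for equality up to a negligible error in norm. By Fannes' inequality, a negligible trace-norm change in a marginal on $O(\ell^2)$ sites changes its entropy negligibly.

### 3.1 Locality estimates

For a set $\mathcal I$ of terms, let $U_{\mathcal I}(s,s')$ be its propagator, and put $U_{\mathcal I}=U_{\mathcal I}(1,0)$. Let $\tau_{\mathcal I}$ denote conjugation by $U_{\mathcal I}(s,s')$, for any $s,s'\in[0,1]$. The functions $g,g_1,g_2,\dots$ below are rapidly decreasing and depend only on $F$.

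We use the Lieb–Robinson bound [16], applied with the weights $(1+r)^{-p}$ for all $p>2$. For $O\in\mathcal A(Z)$ and $O'\in\mathcal A(Z')$ it gives
$$\|[\tau_{\mathcal I}(O),O']\|\le|Z|\,\|O\|\,\|O'\|\,g(\operatorname{dist}(Z,Z')).$$

Let $Z^m$ be the $m$-neighbourhood of $Z$. Let $\mathbb E_Z$ be the normalized partial trace onto $\mathcal A(Z)$. We need four standard facts.

**(L1)** For $O\in\mathcal A(Z)$,
$$\|\tau_{\mathcal I}(O)-\mathbb E_{Z^m}\tau_{\mathcal I}(O)\|\le|Z|\,\|O\|\,g(m).$$
This follows by writing $\mathbb E_{Z^m}$ as an average over unitaries on the complement of $Z^m$.

**(L2)** Suppose $\mathcal J\subset\mathcal I$, and every term of $\mathcal I\setminus\mathcal J$ meets $Z'$. Then for $O\in\mathcal A(Z)$,
$$\|\tau_{\mathcal I}(O)-\tau_{\mathcal J}(O)\|\le|Z|\,\|O\|\sum_{y\in Z'}g_1(\operatorname{dist}(y,Z)).$$
Duhamel's formula gives this with $g_1(m)=\sum_r(2r+1)^2F(r)\,g((m-2r)_+)$. We enlarge $g_1$ so that $g_1(0)\ge1$.

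**(L3)** Two unitaries generated over $[0,1]$ by $G(s)$ and $G'(s)$ differ in norm by at most $\sup_s\|G(s)-G'(s)\|$.

**(L4)** For $\mathcal J\subset\mathcal I$, the path
$$W(s)=U_{\mathcal J}(1,s)\,U_{\mathcal I}(s,0)\,U_{\mathcal J}(0,1)$$
runs from $1$ to $U_{\mathcal I}U_{\mathcal J}^*$. Differentiation shows that its generator is
$$G(s)=\sum_{h\in\mathcal I\setminus\mathcal J}U_{\mathcal J}(1,s)\,h(s)\,U_{\mathcal J}(1,s)^*.$$

### 3.2 Cutting along a ring

Fix $c$ and a sector $X$. Let $\Sigma=Q(c,R+r_0)\setminus Q(c,R)$ be a thin ring. Assume that
$$Y=Q(c,R+r_0+w)\setminus Q(c,R-w)$$
lies in $Q(c,2\ell)\setminus Q(c,\ell)$. Note that $\Sigma^w\subset Y$.

**Lemma 6.** Let $\mathcal I$ be a set of terms whose balls lie in $Q(c,3\ell)$. Let $\mathcal J$ consist of those that miss $\Sigma$. There are unitaries $W_B\in\mathcal A(Y\cap X)$, $W_D\in\mathcal A(Y\setminus X)$ and $V\in\mathcal A(Y)$ such that
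$$U_{\mathcal I}\approx VW_BW_D\,U_{\mathcal J},\qquad\|V-1\|\le K_0\varepsilon .$$
Here $K_0$ depends only on $F$ and $r_0$, and $V$ acts on at most $8r_0(2w+1)^3$ sites.

*Proof.* Let $\Gamma$ be the set of sites of $Q(c,3\ell)$ at distance $\frac12$ from one of the two axes through $c$. A ball in $Q(c,3\ell)$ that misses $\Gamma$ lies in a single quadrant. Counting on each of the $r_0$ square contours of $\Sigma$ gives
$$\#\{y\in\Sigma:\operatorname{dist}(y,\Gamma)\le m\}\le8r_0(m+1). \tag{6}$$

Obtain $\mathcal I'$ and $\mathcal J'$ from $\mathcal I$ and $\mathcal J$ by deleting the terms that meet $\Gamma$. Let $W,G$ be given by (L4) for $(\mathcal I,\mathcal J)$, and let $W',G'$ be given by (L4) for $(\mathcal I',\mathcal J')$.

*The factorized part.* The evolution $U_{\mathcal J'}$ is a product over quadrants. Hence $G'=G'_B+G'_D$, with $G'_B$ supported in $X$ and $G'_D$ outside $X$.

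The terms of radius greater than $w/4$ have negligible total norm. The other terms contributing to $G'$ lie in $\Sigma^{w/2}$. By (L1), $G'_B\approx\mathbb E_YG'_B$ and $G'_D\approx\mathbb E_YG'_D$. Let $W_B$ and $W_D$ be generated by these two truncations. By (L3),
$$W'(1)\approx W_BW_D .$$

*The size of the remainder.* The path $W'(1)W'(s)^*W(s)W'(1)^*$ runs from $1$ to $W(1)W'(1)^*$. Its generator $\widehat G(s)$ is the conjugate of $G(s)-G'(s)$ by
$$W'(1)W'(s)^*=U_{\mathcal I'}(1,s)\,U_{\mathcal J'}(s,1). \tag{7}$$

Write $G-G'=\sum\Theta_{u,r}$, summed over the terms of $\mathcal I$ that meet $\Sigma$. Here $\Theta_{u,r}=\tau_{\mathcal J}(h_{u,r})$ if the term meets $\Gamma$, and $\Theta_{u,r}=(\tau_{\mathcal J}-\tau_{\mathcal J'})(h_{u,r})$ otherwise. In both cases
$$\|\Theta_{u,r}\|\le\varepsilon F(r)(2r+1)^2\sum_{y'\in\Gamma}g_1\big(\operatorname{dist}(y',b(u,r))\big). \tag{8}$$
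In the first case this holds because $g_1(0)\ge1$. In the second it is (L2).

Each of these balls contains a site $y\in\Sigma$. Put
$$g_2(m)=\sum_r(2r+1)^4F(r)\,g_1((m-2r)_+),\qquad g_3(m)=\sum_{v\in\mathbb Z^2,\ |v|\ge m}g_2(|v|).$$
Summing (8) and using (6), we find
$$\|\widehat G(s)\|\le\varepsilon\sum_{y\in\Sigma}\sum_{y'\in\Gamma}g_2(|y-y'|)\le\varepsilon\sum_{m\ge0}8r_0(m+1)g_3(m)=:K_0\varepsilon .$$

*The support of the remainder.* By (8), the terms with $r>w/8$, and those whose ball is farther than $w$ from $\Gamma$, contribute negligibly. Every other ball lies within distance $w/4$ of
$$\Sigma_*=\{y\in\Sigma:\operatorname{dist}(y,\Gamma)\le2w\}.$$
In $\widehat G$, such a term is conjugated by three evolutions: one in $\Theta_{u,r}$ and two in (7). Applying (L1) three times with $m=\lfloor w/4\rfloor$ gives $\widehat G\approx\mathbb E_{\Sigma_*^w}\widehat G$.

Let $V$ be generated by $\mathbb E_{\Sigma_*^w}\widehat G$. By (L3), $V\approx W(1)W'(1)^*$ and $\|V-1\|\le K_0\varepsilon$. By (6), $|\Sigma_*^w|\le8r_0(2w+1)^3$. Since $U_{\mathcal I}=W(1)U_{\mathcal J}$, the lemma follows. ∎

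## 4. Proof of Theorem 1

Set $\varepsilon_0=\min\{1,1/(8K_0)\}$. This depends only on $F$ and $r_0$.

### Part (a)

Let $n=\lfloor\ell/(2w+r_0)\rfloor$ and $Y_0=Q(c,\ell)$. Let $Y_1,\dots,Y_n$ be the successive square rings of width $2w+r_0$ around $Y_0$, and let $E$ be the rest of $\Lambda$. Let $\Sigma_j$ be the middle ring of $Y_j$, of width $r_0$. Put $B_j=Y_j\cap X$ and $D_j=Y_j\setminus X$, with unions $B$ and $D$. By monotonicity and purity,
$$\Delta_\psi(c,X;\ell,2\ell)\le I(Y_0:E|B)_\psi=S(Y_0|B)_\psi+S(Y_0|D)_\psi. \tag{9}$$
The right side depends only on the marginal on $Q(c,2\ell)$.

Delete all terms whose balls are not contained in $Q(c,3\ell)$. By (L2), this changes that marginal negligibly, uniformly in $L$. Then apply Lemma 6 successively to $\Sigma_1,\dots,\Sigma_n$. Up to a negligible error, we may evaluate the right side of (9) in
$$\widetilde\psi=\prod_{j=1}^n\big(V_jW_{B_j}W_{D_j}\big)\,U_{\mathcal J}\,\Omega ,$$
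where no term of $\mathcal J$ meets any $\Sigma_j$. Factors with different $j$ have disjoint supports.

Fix $j$. The unitary $U_{\mathcal J}$ is the product of a unitary on the square enclosed by $\Sigma_j$ and a unitary on the exterior of $\Sigma_j$. So $U_{\mathcal J}\Omega$ still satisfies (1) for the ring $\Sigma_j$. By monotonicity it satisfies
$$I(Y_{<j}:Y_{>j}|B_j)=0 .$$
Each factor in the product, other than $V_j$, acts within one of $Y_{<j}$, $Y_{>j}$, $B_j$ or $D_j$. Such factors preserve this equality. It therefore holds exactly for $\phi_j=V_j^*\widetilde\psi$.

Since $\|V_j-1\|\le\frac18$, Corollary 5 applies to $\widetilde\psi$. It bounds (9) by
$$O\big(w^3n^{-1/2}\log n\big)=O\big(\ell^{\,7\alpha/2-1/2}\log\ell\big)=O(\ell^{-\kappa}).\qquad∎$$

### Part (b)

We switch on the evolution in a bounded number of patches, and show that each patch barely changes $\gamma_\ell$. This is a quantitative form of the deformation argument in [1, 11].

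**Lemma 7.** Let $Z$ and $X$ be disjoint sets. Suppose that $Z$ misses $Q(c,2r)$, and that $X$ agrees with a sector inside $Q(c,2r)$. For every unit vector $\phi$ and every unitary $V$ on $Q=Q(c,r)$,
$$|S(Z|X)_{V\phi}-S(Z|X)_\phi|\le\Delta_\phi(c,X;r,2r).$$

*Proof.* The quantities $S(Z|X\setminus Q)$ and $\Delta(c,X;r,2r)$ are the same in $\phi$ and $V\phi$. In each of the two states, monotonicity gives
$$0\le S(Z|X\setminus Q)-S(Z|X)=I(X\cap Q:Z\,|\,X\setminus Q)\le\Delta(c,X;r,2r).\qquad∎$$

**Patches.** Both versions of $\gamma_\ell$ depend only on the marginal on $ABC$. By (L2), at negligible cost we may delete the terms not contained in the $\ell$-neighbourhood of $ABC$. By (L3), we may then delete the terms of radius greater than $w$.

Partition this neighbourhood into $N$ tiles of diameter at most $\ell/1000$, with $N$ bounded by an absolute constant. Let $\psi_k$ be the result of evolving $\Omega$ with the remaining terms centred in the first $k$ tiles. Then $\psi_0=\Omega$, and $\gamma_\ell(\psi_N)$ differs negligibly from $\gamma_\ell(\psi)$. Part (a) applies to every $\psi_k$.

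By (L4), (L1) and (L3), we have $\psi_k\approx V^{(k)}\psi_{k-1}$, where $V^{(k)}$ is a unitary on the $2w$-neighbourhood of tile $k$. This set has diameter at most $\ell/500$.

**Geometry.** Choose a site $y$ in this set. Consider its distances to the nearest horizontal line and the nearest vertical line of the cell grid. At least one of the following cases applies.

1. Both distances are at most $\ell/5$. Take $c$ to be the nearest cell corner, and $r=\lceil\ell/4\rceil$.
2. One is at most $\ell/50$ and the other exceeds $\ell/5$. Take $c$ to be a half-integer point of the nearer line, next to the perpendicular projection of $y$, and $r=\lceil\ell/20\rceil$.
3. Both exceed $\ell/50$. Take $c$ at distance $\frac12$ from $y$, and $r=\lceil\ell/200\rceil$.

In each case $V^{(k)}$ is supported in $Q(c,r)$, and every grid line crossing $Q(c,2r)$ passes through $c$.

Inspection of the two partitions shows that at most three of $A,B,C,D$ meet $Q(c,2r)$, and each does so in a sector. The complement of a sector is a sector, so every union of these regions also agrees there with a sector. For the Levin–Wen partition, at least one of $A$ and $C$ misses $Q(c,2r)$.

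**Conclusion.** For the Levin–Wen partition, suppose by symmetry that $C$ misses the square. Write
$$2\gamma^{\rm LW}_\ell=S(C|B)-S(C|AB).$$

In a pure state, $\gamma_\ell^{\rm KP}$ is symmetric in all four regions. Let $Z$ be a region that misses the square, and let $X_1,X_2$ be two of the others. Then
$$\gamma^{\rm KP}_\ell=S(Z|X_1)+S(Z|X_2)-S(Z|X_1X_2)-S(Z).$$

In both cases, Lemma 7 and part (a) at scale $r\ge\ell/200$ give
$$|\gamma_\ell(V^{(k)}\psi_{k-1})-\gamma_\ell(\psi_{k-1})|=O(\ell^{-\kappa}).$$
By Fannes' inequality on subsets of $ABC$, replacing $V^{(k)}\psi_{k-1}$ by $\psi_k$ has negligible cost. Summing over the $N$ patches proves (b). ∎

## 5. Proof of Corollary 2

We use two published results.

**Gap stability [5].** Let $H_0$ be a local commuting-projector Hamiltonian satisfying the topological order conditions TQO-1 and TQO-2. Let $\|v_{u,r}\|\le\eta e^{-\mu r}$, with $\eta$ below a constant independent of $L$. Then for large $L$ and all $s\in[0,1]$, the lowest band of $H_s=H_0+sH_1$, which continues the ground space of $H_0$, is separated from the rest of the spectrum by at least $\frac12$.

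The two conditions hold for the toric code [5], for quantum double models [17] and for Levin–Wen models [18].

**Spectral flow [19].** Given such a gap, the lowest band at $s=1$ is the image of the ground space of $H_0$ under the evolution generated by
$$\int_{\mathbb R}\chi(t)\,e^{itH_s}H_1e^{-itH_s}\,dt .$$
Here $\chi$ is real and bounded, decays faster than every power, and depends only on the gap bound $\frac12$.

Let $\widetilde v_u(s)$ be this integral with $H_1$ replaced by $\sum_rv_{u,r}$ in the middle factor. Put
$$h_{u,0}=\mathbb E_{\{u\}}\widetilde v_u,\qquad h_{u,r}=(\mathbb E_{b(u,r)}-\mathbb E_{b(u,r-1)})\widetilde v_u\quad(r\ge1).$$
For $\eta\le1$, the Hamiltonians $H_s$ obey an exponential Lieb–Robinson bound with a uniform velocity [16]. Split the integral at $|t|=ar$, for a small constant $a$. The Lieb–Robinson bound controls the short times, and the decay of $\chi$ controls the long times. This gives $\|h_{u,r}(s)\|\le\eta F(r)$, with $F$ rapidly decreasing and independent of $\eta$ and $L$.

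Thus every ground state of $H_0+H_1$ has the form $U\Omega$, where $U$ is $\eta$-weak and $\Omega$ is a ground state of $H_0$. Choose $\eta_0$ below both the gap stability threshold and $\varepsilon_0(F,r_0)$, and apply Theorem 1. ∎

## 6. The error bound cannot be superpolynomial

Kim's first-order bound [6] is superpolynomial in $\ell$. For weak evolutions, a power law can appear already at second order.

**Proposition 8.** In Theorem 1(b), $K\ell^{-\kappa}$ cannot be replaced by a rapidly decreasing function of $\ell$, even when $\Omega$ is a product state of qubits.

*Proof.* Take $\Omega=|0\cdots0\rangle$ and the Levin–Wen partition. In the top row of sites of the block, choose consecutive sites $b_0\in A$, $b_1,\dots,b_\ell\in B$ and $b_{\ell+1}\in C$. Let $y_i\in D$ be the site above $b_i$. With $\sigma^+=|1\rangle\langle0|$, put
$$G=\sum_{i=0}^\ell\sigma^+_{y_i}\big(\sigma^+_{b_i}-\sigma^+_{b_{i+1}}\big),\qquad\psi=e^{\theta(G-G^*)}\Omega .$$
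For small $\theta\ell$ we have $\psi=\Omega+\theta G\Omega+O(\theta^2\ell^2)$.

The two rows always carry equal numbers of excitations. So the marginal on the $b$-row is block diagonal in that number. Up to a trace-norm error $O(\theta^3\ell^3)$, it equals
$$(1-\theta^2\operatorname{tr}M)\oplus\theta^2M$$
on the sectors with zero and one excitation. Here $M$ is the Laplacian of the path $b_0,\dots,b_{\ell+1}$. The marginal on a subset $Z$ has the same form, with the principal submatrix $M_Z$ in place of $M$.

Terms linear in $\operatorname{tr}M_Z$ cancel in $I(A:C|B)$. Fannes' inequality therefore gives
$$I(A:C|B)=c_\ell\,\theta^2+O\big(\theta^3\ell^3(\ell+\log\tfrac1\theta)\big),$$
where $c_\ell$ is the signed sum of $-\operatorname{tr}M_Z\log M_Z$ over $Z=AB,BC,B,ABC$, with signs $+,+,-,-$.

Let $p_Z(t)=\det(M_Z+t)$. Integrating $\log(\lambda+t)$ for each eigenvalue $\lambda$ gives
$$c_\ell=\int_0^\infty\log\frac{p_{AB}\,p_{BC}}{p_B\,p_{ABC}}\,dt .$$
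By symmetry $p_{AB}=p_{BC}$. The Desnanot–Jacobi identity gives $p_Bp_{ABC}=p_{AB}^2-1$. So the integrand is at least $p_{AB}^{-2}$.

The matrix $M_{AB}$ has determinant one, and the diagonal entries of its inverse are $1,\dots,\ell+1$. Hence $p_{AB}(t)\le e^{t(\ell+1)(\ell+2)/2}$, and
$$c_\ell\ge\frac1{(\ell+1)(\ell+2)} .$$

Take $\theta=\ell^{-7}$. For large $\ell$ the evolution is $\varepsilon_0$-weak and $\gamma^{\rm LW}_\ell(\psi)\ge\frac14\ell^{-16}$, while $\gamma_\ell^{\rm LW}(\Omega)=0$. ∎
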